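# Computational Privacy Helps a Trusted Curator Count Distinct Items

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether a trusted curator can release counts more accurately when privacy need only hold against efficient observers. We show that it can, assuming subexponentially secure one-way functions and zaps. For counting distinct or $k$-occurring items in time windows over $T$ steps, we give an efficiently recognizable class of streams on which an efficient computationally private mechanism has error $T^{o(1)}$, while every efficient statistically private mechanism has error $T^{1/2-o(1)}$. The latter is essentially the worst-case error over all streams. We also give a sensitivity-one statistic with a gap of $T^{1/4}$ versus $T^{1/2-o(1)}$ and no restriction on the stream. Earlier separations in the central model asked the curator to output a proof or a program. Here it outputs numbers, judged by additive error, which answers a question of Vadhan (2017).

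## 1 Introduction

The number of distinct items in a time window measures, for example, the reach of an advertising campaign. Ghazi, Kumar, Manurangsi and Nelson [GKMN23] studied this task under differential privacy. When an item's whole history over $T$ steps must be protected, they showed that the worst-case error is $\tilde\Theta(\sqrt T)$. Their notion of privacy is the usual statistical one.

**Definition 1 (DP [DMNS06, DKM+06]).** A mechanism $M$ is $(\epsilon,\delta)$-DP if $\Pr[M(D)\in O]\le e^\epsilon\Pr[M(D')\in O]+\delta$ for all neighbors $D,D'$ and all events $O$.

Real observers have limited computing power, which suggests a relaxation.

**Definition 2 (CDP [MPRV09, BCV16]).** A mechanism $M$ is $\epsilon$-CDP if there is a possibly inefficient $(\epsilon,\mathrm{negl})$-DP mechanism $M^*$ such that, on every input $D$, polynomial-size circuits distinguish $M(D)$ from $M^*(D)$ with negligible advantage.

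This simulation-based definition implies the more common indistinguishability-based one.

The relaxation is known to help when data is split between parties [MMP+10]. For a single curator releasing numbers, the known results are negative. Groce, Katz and Yerukhimovich [GKY11] showed that it does not reduce the $\ell_p$ error of constant-dimensional outputs. Bun, Chen and Vadhan [BCV16] extended this barrier to logarithmic dimension.

The latter paper also found a task with an efficient CDP mechanism and no efficient DP mechanism. That task is to output a cryptographic proof. Vadhan [Vad17, Open Problem 10.7] asked whether such a separation holds for a natural utility measure, such as the error in answering counting queries.

### 1.1 Our Contributions

We give such a separation under the assumptions of [BCV16]. The queries are the time-window counts of [GKMN23], and the gap in error is essentially the largest possible. A second separation holds for all inputs, at the price of a less natural statistic.

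Both come from one construction, which we call a *vault*. It forces any accurate and private list of numbers to encode an NP witness in its noise.

As in [BCV16] and in Vadhan's question, the lower bounds concern *efficient* DP mechanisms. An inefficient one matches our upper bounds.

### 1.2 Organization

Section 2 fixes the setting, and Section 3 states and outlines the results. Section 4 collects tools. Section 5 builds vaults, Sections 6 and 7 prove the two separations, and Section 8 lists open questions.

## 2 Setting

### 2.1 Queries and Utility

A stream specifies the number $S^t_u$ of occurrences of each item $u$ at each step $t\in[T]$. The time-window query $\mathrm{CntOcc}^{\ge k}(t_1,t_2)$ counts the items with at least $k$ occurrences in $[t_1,t_2]$. The case $k=1$ counts distinct items.

A mechanism has $(\alpha,\beta)$-utility on a stream if each answer is within $\alpha$ of the truth with probability at least $1-\beta$. It is *online* if it answers every query about times up to $t$ at step $t$.

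### 2.2 Neighboring Notions

*Item-level* neighbors differ in the occurrences of one item.

For *event-level* privacy we let occurrences carry attributes. Then $S^t_u$ is a string of at most $T$ bits, empty if $u$ does not occur, and neighbors differ in one pair $(u,t)$.

### 2.3 Efficiency and Assumptions

"Efficient" means computed by randomized circuits of size $\mathrm{poly}(T)$, and "negligible" means $T^{-\omega(1)}$. All claims are for sufficiently large $T$.

**Assumption 3.**

1. There are a polynomial-time function $F$ and $c>0$ such that, for large $\kappa$, circuits of size $2^{\kappa^c}$ invert $F$ on a random $\kappa$-bit input with probability at most $2^{-\kappa^c}$.
2. NP has *zaps* [DN07]. These are perfectly complete two-message proofs whose first message is a random string. With all but negligible probability over that string, no false statement has an accepted proof. For every first message, proofs made from different witnesses are indistinguishable to polynomial-size circuits.

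## 3 Results and Overview

### 3.1 Highlights

**Theorem 4 (Item-level).** Under Assumption 3, for every $k\ge1$ there is an efficiently recognizable class $\mathcal S_T$ of streams with the following properties.

1. An efficient online mechanism for time-window $\mathrm{CntOcc}^{\ge k}$ is item-level $o(1)$-CDP on all streams. On every stream in $\mathcal S_T$, all its errors are $T^{o(1)}$ except with negligible probability.
2. For some $\alpha=T^{1/2-o(1)}$ and every constant $\epsilon$, no efficient item-level $(\epsilon,T^{-1/2})$-DP mechanism has $(\alpha,0.01)$-utility on all of $\mathcal S_T$. This holds for offline mechanisms, for windows of length one, and on average over a samplable distribution.

Windows of length one are ordinary counting queries, namely one-way marginals. Some restriction on the streams is necessary, because the worst-case $\sqrt T$ lower bound comes from an efficient attack [BUV18].

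**Theorem 5 (Event-level).** Under Assumption 3, there are efficiently computable functions $g_t$ with values in $[0,1]$ such that the statistic $f_t=\sum_{u\in[U]}g_t(S_u^1,\dots,S_u^t)$, $t\in[T]$, over $U=T^{1/2-o(1)}$ items has the following properties.

1. An efficient online event-level $o(1)$-CDP mechanism has maximum error $O(T^{1/4})$ on every stream, except with negligible probability.
2. For every constant $\epsilon$, no efficient event-level $(\epsilon,T^{-1/2})$-DP mechanism has $(U/100,0.01)$-utility on all streams.

| Setting | Efficient CDP, upper | Efficient DP, lower | Efficient DP, upper |
|---|---|---|---|
| Item-level, streams in $\mathcal S_T$ | $T^{o(1)}$ | $T^{1/2-o(1)}$ | $\tilde O(\sqrt T)$ [GKMN23] |
| Event-level, all streams | $O(T^{1/4})$ | $T^{1/2-o(1)}$ | $\tilde O(\sqrt T)$ (Gaussian noise) |

### 3.2 Algorithmic Overview

We start from a variant of the task in [BCV16]. Several records each hold a secret key. Any key yields a *token*, which is a proof that its maker knows some key. Tokens from different keys look alike, but no efficient DP algorithm can produce one.

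A vault stores a vector $s$ so that a token is what one needs to release $s$ privately. We express validity of a token as a 3-CNF formula. Each assignment to a small set of variables receives a noisy share of $s$. The shares are masked so that those along any satisfying assignment add up to about $s$. Our mechanism makes a token, privately selects a stored copy of each share it needs, and outputs the sum.

### 3.3 Overview of the Lower Bounds

An arbitrary mechanism outputs only numbers, so we must recover a token from them. We correlate the output with the noise in each share, and prove three facts.

- The masks force these correlations to nearly solve a linear relaxation of the formula.
- Privacy forces the solution to be sparse. Only a few random copies of each share can be read from the data, and a large correlation reveals which.
- If the output follows $s$, the solution is far from zero.

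A sparse nonzero solution decodes to a satisfying assignment, and hence to a token.

### 3.4 Related Work

The closest work is [BCV16], from which we take the use of zaps with brute-force extraction. Ghazi, Ilango, Kamath, Kumar and Manurangsi [GIKKM23] separated CDP from DP even for unbounded DP mechanisms. They assume differing-inputs obfuscation and keyless hash functions, and their task is to output a circuit. Their result and ours are incomparable. We know of no earlier central-model separation for additive error.

Ullman and Vadhan [UV11] combine signatures with PCPs to prove that private synthetic data is hard to generate. There the output format forces a witness to appear, whereas our outputs are unconstrained.

Our correlation tests belong to the fingerprinting method [BUV18]. The masks form a span program [KW93] over Sherali–Adams consistency equations. Lemma 13 is a linear, approximate relative of the combinatorial gap theorem of Barto and Kozik [BK22]. The vault and its analysis are, to our knowledge, new.

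## 4 Preliminaries

### 4.1 Tokens

Let $\lambda$ be a security parameter and $\kappa=\lceil(2\lambda)^{1/c}\rceil$. Assumption 3 gives a pseudorandom generator $G:\{0,1\}^\lambda\to\{0,1\}^\kappa$ [HILL99].

Public parameters $pp$ consist of a first zap message and strings $z_1,\dots,z_\lambda$. A *key* for $pp$ is any $a\in\{0,1\}^\kappa$ with $F(a)\in\{z_1,\dots,z_\lambda\}$. In the *honest distribution*, the zap message and $a_1,\dots,a_\lambda$ are uniform, and $z_i=F(a_i)$.

A *token* consists of strings $ct_1,ct_2$ and an accepted zap that $ct_j\oplus G(r)$ is a key for some $j$ and $r$. To make a token from a key $a$, pick random $r_1,r_2$, set $ct_1=a\oplus G(r_1)$ and $ct_2=G(r_2)$, and use the witness $(1,r_1)$.

**Lemma 6.** For every $pp$, tokens made from any two keys $a,a'$ are indistinguishable to circuits of size $\mathrm{poly}(\lambda)$.

*Proof.* We use the two-witness hybrid of [FS90]. Write $(a_1,a_2;j)$ when $ct_1,ct_2$ mask $a_1,a_2$ and the witness uses $ct_j$. In the sequence
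$$(a,0;1),\ (a,a';1),\ (a,a';2),\ (a',a';2),\ (a',a';1),\ (a',0;1),$$
each step changes either the witness or a string whose seed the proof does not use. ∎

The usual encoding of the verifier gives a 3-CNF $\varphi_{pp}$ on $\nu=\lambda^{O(1)}$ variables. Tokens and satisfying assignments are efficiently convertible into each other.

### 4.2 Choice of Parameters

Security is nonuniform, so there is a function $b(\lambda)\to\infty$ with two properties. Circuits of size $\lambda^{b(\lambda)}$ have advantage at most $\lambda^{-b(\lambda)}$ in Lemma 6, and the zap's soundness error is at most $\lambda^{-b(\lambda)}$.

Let $w$ be the largest integer at most $\ln\ln T$ with $b(\lceil T^{1/w^8}\rceil)\ge w^9$. Then $w\to\infty$. Set
$$\Lambda=\lceil\ln T\rceil,\quad \lambda=\lceil T^{1/w^8}\rceil,\quad L=2w^2\Lambda,\quad n=4w^5\Lambda,\quad h=n/2+L,$$
$$R=\lceil(n+1)\Lambda^2e^{16\Lambda/w}\rceil,\quad K=w^7,\quad d=3K,\quad m=\lfloor T/(2^dR\Lambda^2)\rfloor .$$

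Since $\lambda^{b(\lambda)}\ge T^w$, Lemma 6 and soundness hold in terms of $T$ as well. The quantities $R$, $256^K$ and $\nu^d$ are $T^{o(1)}$, and $m=T^{1-o(1)}$. Also $\lambda$ exceeds every power of $\log T$.

**Lemma 7.** Let $\epsilon$ be constant. Let $B$ be an efficient algorithm that receives $pp$ and $\lambda$ records, and is $(\epsilon,\delta)$-DP in the records for each $pp$. On honest records $(pp,a_i)$, it outputs a token with probability at most $\lambda\delta+\mathrm{negl}$.

*Proof.* Let $E_i$ be the event that $ct_j\oplus G(r)$ is a preimage of $z_i$ for some $j,r$. By soundness, up to negligible probability, outputting a token implies some $E_i$.

Suppose record $i$ is left blank. Running $B$ and trying all seeds is then an attack on $F$ of size $2^\lambda\mathrm{poly}(T)\le2^{2\lambda}$, so $E_i$ has probability at most $2^{-2\lambda}$. By privacy, $\Pr[E_i]\le e^\epsilon2^{-2\lambda}+\delta$ on the real input. Sum over $i$. ∎

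### 4.3 Tools from Differential Privacy

The first tool is a thresholded exponential mechanism [MT07, BNS13]. Suppose candidates have nonnegative scores that change by at most $2$ between neighbors, and at most $T$ scores are positive. The procedure Select gives weight $e^{\mathrm{score}/w}$ to each candidate of positive score and weight $e^{L/(2w)}\ge T^w$ to $\bot$. It samples in proportion to weight.

**Lemma 8.** Select is $(4/w,\mathrm{negl})$-DP. If some score is at least $L$, it returns $\bot$ with probability at most $T^{-w}$.

*Proof.* The second claim is immediate. For the first, weights present on both inputs differ by a factor of at most $e^{2/w}$. On either input, the remaining weights sum to at most $3T$, which is at most a fraction $\zeta=3T^{1-w}$ of either normalizer. Hence
$$\Pr_D[O]\le e^{2/w}(e^{2/w}+\zeta)\Pr_{D'}[O]+\zeta\le e^{4/w}\Pr_{D'}[O]+4\zeta.\qquad∎$$

The second tool is a simple max-information bound (compare [RRST16]).

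**Lemma 9.** Let $V=(V_1,\dots,V_n)$ have independent entries, and let $Y$ be a finitely supported $(\epsilon,\delta)$-DP function of $V$. Let $V'$ be an independent copy of $V$. For every event $E$,
$$\Pr[(V,Y)\in E]\le(2e^\epsilon)^n\Pr[(V',Y)\in E]+2n\delta .$$

*Proof.* Let $P_i$ be the law of $Y$ given $V_1,\dots,V_i$. Independence and privacy give $P_i(O)\le e^\epsilon P_{i-1}(O)+\delta$ for every $O$. Applying this to $O_i=\{y:P_i(y)>2e^\epsilon P_{i-1}(y)\}$ gives $P_i(O_i)\le2\delta$. So, except with probability $2n\delta$, we have $P_n(Y)\le(2e^\epsilon)^nP_0(Y)$. ∎

## 5 Vaults

### 5.1 Construction

**Labels and shares.** Fix $pp$. A *position* is a set $J$ of at most $d$ variables, and $\mathcal J$ is the set of positions. A *label* at $J$ is a pair $\ell=(J,\sigma)$ with $\sigma\in\{0,1\}^J$. It is *legal* if $\sigma$ falsifies no clause of $\varphi_{pp}$ whose variables lie in $J$. The *root* $o$ is the label at $\emptyset$.

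For each legal $(J,\sigma)$ with $|J|<d$ and each variable $v\notin J$, we have a constraint $C$:
$$\theta(J,\sigma)-\sum_{\sigma'}\theta(J\cup\{v\},\sigma')=0,$$
where $\sigma'$ ranges over the legal extensions of $\sigma$. Write this as $\sum_\ell A_{C\ell}\theta(\ell)=0$.

Given $s\in\mathbb R^m$ and *masks* $\rho_C\in\mathbb R^m$, the *share* of a legal label is
$$\mathrm{sh}_\ell(s,\rho)=\mathbf 1[\ell=o]\,s+\sum_CA_{C\ell}\rho_C .$$
If $x$ satisfies $\varphi_{pp}$, the indicator vector of the labels $(J,x|_J)$ solves every constraint. The masks therefore cancel:
$$\sum_{J\in\mathcal J}\mathrm{sh}_{(J,x|_J)}(s,\rho)=s.\tag{1}$$

**Records.** Let $\mathbb F$ be a field of size $2^{O(m\log T)}$ whose elements encode the vectors in $\{-3T,\dots,3T\}^m$, with unused elements read as $0$. Identify $[n]$ with nonzero elements of $\mathbb F$.

A *vault* is a list of $Q=\lambda+n|\mathcal J|=T^{o(1)}$ records in fixed slots.

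- There are $\lambda$ *key records*, each a pair $(pp,a)$.
- There is a *ballot* for each $J\in\mathcal J$ and $i\in[n]$. It has one entry for each label $\ell$ at $J$ and each *copy* $j\in[R]$. An entry is blank or an element of $\mathbb F$.

Each record fits in $T/2$ bits, by the choice of $m$. Malformed records count as blank. Neighboring vaults differ in one slot.

**Scores.** The score of $pp$ is the number of key records containing $pp$ and a key for it.

A *candidate* for a label $\ell$ is a copy $j$ together with a polynomial $P$ over $\mathbb F$ of degree less than $h$. Its *value* is $P(0)$. Among the nonblank entries for $(\ell,j)$, suppose the entry of ballot $i$ equals $P(i)$ for $n_+$ values of $i$ and differs for $n_-$ values. The candidate's score is $\max\{0,n_+-n_--h+1\}$.

A positive score places $P$ within the unique decoding radius of the nonblank entries. So each copy has at most one such $P$, and the Berlekamp–Welch algorithm finds it.

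### 5.2 Algorithm

The mechanism Open works as follows. It outputs $0$ if any selection returns $\bot$.

1. Select $pp$.
2. Take a key for $pp$ from the records, make a token, and convert it to a satisfying assignment $x$.
3. For each position $J$, Select a candidate for the label $(J,x|_J)$.
4. Output the sum of the selected values.

**Definition 10.** A vault is *good for* $s$ if the following hold.

- All key records contain the same $pp$ and a key for it.
- Every legal label has a candidate of score at least $L$.
- For some masks $\rho$, every positive-score candidate of every legal label $\ell$ has value within $\Lambda+2$ of $\mathrm{sh}_\ell(s,\rho)$ in each coordinate.

Goodness can be checked by linear programming. Put $\Delta=|\mathcal J|(\Lambda+2)=T^{o(1)}$.

**Lemma 11.** Open is efficient and $(4/w)$-CDP. On a vault good for $s$, its output is within $\Delta$ of $s$ in each coordinate, except with negligible probability.

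*Proof.* Accuracy follows from Lemma 8 and (1).

For privacy, let $\mathrm{Open}^*$ instead use the lexicographically first key for the selected $pp$, found by brute force. Steps 3 and 4 are efficient, so Lemma 6 makes the two outputs indistinguishable.

In $\mathrm{Open}^*$, a key record affects only step 1. Given $pp$ and $x$, a ballot affects only the selection at its own position. So $\mathrm{Open}^*$ is $(4/w,\mathrm{negl})$-DP by Lemma 8. ∎

### 5.3 Lower Bound

The *random vault for* $s$ is generated as follows, with all choices independent.

1. Draw honest key records.
2. Draw masks $\rho_C\sim N(0,mI_m)$.
3. For each legal $\ell$ and copy $j$, draw $e_{\ell j}\sim N(0,I_m)$ and put $c_{\ell j}=\mathrm{sh}_\ell(s,\rho)+e_{\ell j}$.
4. Round and clip $c_{\ell j}$ to an element of $\mathbb F$. Choose a uniform polynomial $P_{\ell j}$ of degree less than $h$ with this constant term, as in Shamir sharing [Sha79].
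5. For each $(\ell,j)$ and $i\in[n]$, toss a fair coin called a *vote*. On heads, ballot $i$ at the position of $\ell$ receives the entry $P_{\ell j}(i)$. All other entries are blank.

A copy is *alive* if it has at least $h$ heads. Since $L^2/n=\Lambda/w$, Hoeffding's inequality gives
$$\Pr[\text{a given copy is alive}]\le e^{-2\Lambda/w}.\tag{2}$$

**Lemma 12.** For $s\in[0,T]^m$, except with negligible probability, the random vault for $s$ is good for every $s'$ with $\|s'-s\|_\infty\le1$.

*Proof.* We use the binomial estimate $\Pr[\mathrm{Bin}(n,\frac12)=\frac n2+r]\ge e^{-4r^2/n}/(n+1)$. It shows that a copy has $n/2+2L$ heads, and hence score above $L$, with probability at least $\Lambda^2/R$. So a given label lacks such a copy with probability at most $e^{-\Lambda^2}$.

Except with negligible probability, all noise coordinates are at most $\Lambda$ in absolute value and all mask coordinates at most $\Lambda\sqrt m$. A label occurs in at most $\nu+d$ constraints, so nothing is clipped. Finally, a positive-score candidate agrees with $P_{\ell j}$ at $h$ points and so equals it. ∎

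Next we show that sparse approximate solutions of the constraints contain satisfying assignments.

**Lemma 13.** Let $\gamma>0$, and let $\theta$ be a real function on labels that vanishes on illegal ones. Suppose that:

- (a) every constraint holds up to error $\gamma$;
- (b) at each position, at most $K$ labels have $|\theta|>\gamma$;
- (c) $|\theta(o)|\ge256^{K+1}\gamma$.

Then a satisfying assignment can be found efficiently from $\theta$.

*Proof.* Call $|\theta(\ell)|$ the weight of $\ell$. Applying (a) at most three times gives the following fact. A label at $J$ of weight at least $t\ge14\gamma$ has an extension of weight at least $(t-7\gamma)/8\ge t/16$ at $J\cup I$, whenever $|I|\le3$ and $|J\cup I|\le d$.

Let $t_i=256^{K+1-i}\gamma$. At stage $i$ we hold a position $J$ with $|J|\le3i$ and $i+1$ labels at $J$ of weight at least $t_i$. By (c), we can start at stage $0$ with the root. By (b), stage $K$ is impossible.

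At stage $i<K$, fix one of these labels, $\sigma$. Suppose that for some $I$ with $|I|\le3$, it has two extensions at $J\cup I$ of weight at least $t_{i+1}$. Each of the other $i$ labels has one such extension, so we move to stage $i+1$ with position $J\cup I$.

Otherwise, for every such $I$ there is exactly one extension $\sigma_I$ of weight at least $t_{i+1}$. By the fact above, its weight is at least $t_i/16$. For $v\in I$, the label $\sigma_{\{v\}}$ therefore has an extension at $J\cup I$ of weight at least $t_i/256=t_{i+1}$. That extension must be $\sigma_I$.

So the assignment $x(v)=\sigma_{\{v\}}(v)$ agrees with $\sigma_I$ on $I$, for every $I$. Each $\sigma_I$ has nonzero weight and is thus legal. Taking $I$ to be the variables of a clause shows that $x$ satisfies it. ∎

We can now prove that an efficient DP mechanism barely follows the vector in a vault. Put
$$\Xi=256^{K+2}QR\Lambda\sqrt T=T^{1/2+o(1)}.$$

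**Lemma 14.** Fix a constant $\epsilon$ and a polynomial size bound, and let $\delta=T^{-1/2}$. Let $M$ be any $(\epsilon,\delta)$-DP circuit within the size bound that maps vaults to $[-1,1]^m$. Let $\mu(s)$ be its expected output on the random vault for $s$. Then for every $s\in[0,T]^m$,
$$\sum_{t=1}^m\Big|\frac{\partial\mu_t}{\partial s_t}(s)\Big|\le\Xi .$$

*Proof.* Fix $s$. After negating some output coordinates, we may assume that all these derivatives are nonnegative. Let $y$ be the output, and define
$$\theta(\ell)=\sum_{j\in[R]}\langle y,e_{\ell j}\rangle$$
for legal $\ell$, and $\theta(\ell)=0$ otherwise. Shifting $s$ has the same effect on the vault as shifting every $e_{oj}$. Differentiating the Gaussian density gives
$$\sum_t\frac{\partial\mu_t}{\partial s_t}=\mathbb E\,\theta(o).\tag{3}$$

Put $\tau=\Lambda\sqrt m$ and $\gamma=2R\tau$. Since $\|y\|_2\le\sqrt m$, the inner product of $y$ with an independent standard Gaussian vector exceeds $\tau$ in absolute value with negligible probability.

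*Step 1: the constraints nearly hold.* Condition on $pp$. For a constraint $C$, let
$$\xi_C=\sum_{\ell,j}A_{C\ell}e_{\ell j}-\rho_C/m .$$
In each coordinate, the covariance of $\xi_C$ with $c_{\ell j}$ is $A_{C\ell}-A_{C\ell}=0$. These variables are jointly Gaussian, so $\xi_C$ is independent of all the $c_{\ell j}$, and hence of $y$. Its coordinates have variance at most $3R+1$. Except with negligible probability, then,
$$\Big|\sum_\ell A_{C\ell}\theta(\ell)\Big|=\big|\langle y,\xi_C\rangle+\langle y,\rho_C\rangle/m\big|\le\sqrt{3R+1}\,\tau+\|\rho_C\|_\infty\le\gamma/2 .$$

*Step 2: the solution is sparse.* Call a copy *exposed* if $|\langle y,e_{\ell j}\rangle|>\tau$. A copy that is not alive contributes fewer than $h$ evaluations of $P_{\ell j}$, and these are uniform whatever its constant term. Given the votes, $y$ is thus independent of that copy's noise. So, except with negligible probability, every exposed copy is alive.

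Fix a position $J$, and condition on everything except the votes at $J$ and the coins of $M$. Let $V_i$ be the vector of votes of ballot $i$ at $J$. The $V_i$ are independent, and each affects one record. The set $Y$ of exposed copies at $J$ is a function of $y$, so it is $(\epsilon,\delta)$-DP in $V$.

Under independently redrawn votes, $K$ specified copies are all alive with probability at most $e^{-2K\Lambda/w}=e^{-2w^6\Lambda}$, by (2). For large $T$ we also have $(2e^\epsilon)^n\le e^{w^6\Lambda}$. Lemma 9 gives
$$\Pr[\,|Y|\ge K\text{ and all of }Y\text{ is alive}\,]\le e^{-w^6\Lambda}+2n\delta .$$
A label with no exposed copy has $|\theta|\le R\tau=\gamma/2$. Hence, except with probability $2n|\mathcal J|\delta+\mathrm{negl}$, every position has fewer than $K$ labels with $|\theta|>\gamma/2$.

*Step 3: extraction.* Define an algorithm $B$ on $pp$ and $\lambda$ key records. It generates the ballots itself, which needs only $pp$ and $s$. It then runs $M$, computes $\theta$, applies Lemma 13, and converts the result to a token.

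Finite precision causes no difficulty. At precision $2^{-T}$, the ballots change with negligible probability and each $\theta(\ell)$ moves by less than $1$. The slack between $\gamma/2$ and $\gamma$ absorbs this.

The algorithm $B$ is efficient and $(\epsilon,\delta)$-DP in the key records. By Lemma 7, it succeeds with probability at most $\lambda\delta+\mathrm{negl}$. Together with Steps 1 and 2, this gives
$$\Pr\big[|\theta(o)|\ge256^{K+1}\gamma+1\big]\le2Q\delta+\mathrm{negl}.$$

Finally, $|\theta(o)|\le\sum_j\|e_{oj}\|_1$, and the part of this sum above $Rm\Lambda$ has negligible expectation. Therefore
$$\mathbb E|\theta(o)|\le256^{K+1}\gamma+2+2QRm\Lambda\delta\le\Xi ,$$
and (3) completes the proof. ∎

For the next two sections, put $H=100\Delta$ and $U=\lfloor m/(\Lambda H\Xi)\rfloor=T^{1/2-o(1)}$.

## 6 Item-Level DP: Proof of Theorem 4

Take $T$ even. There are $Q$ *vault items* and $U$ *ordinary items*. The occurrence pattern of each vault item during the first $T/2$ steps spells out one record. Steps $T/2+2t$, for $t\in[m]$, are called *probes*. Let $N_t$ be the number of ordinary items occurring at the $t$-th probe.

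The class $\mathcal S_T$ consists of the streams satisfying the following conditions.

- Every multiplicity is $0$ or $k$.
- Vault items occur only in the first half, and ordinary items only in the second.
- Every ordinary item occurs at every second-half step that is not a probe.
- The vault is good for $N=(N_1,\dots,N_m)$.

This class is efficiently recognizable.

### 6.1 Algorithm

Answer $0$ for windows inside the first half. At time $T/2$, run Open on the vault. Use coordinate $t$ of its output for the window consisting of the $t$-th probe alone. Answer $U$ for all other windows.

Changing one item changes at most one record, so Lemma 11 gives privacy on all streams.

Every window of the last kind contains a second-half step that is not a probe. On $\mathcal S_T$, all errors are therefore at most $\max\{Q,\Delta\}=T^{o(1)}$, except with negligible probability.

### 6.2 Lower Bound

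Draw $s$ uniformly from $[U/3,2U/3]^m$ and draw the random vault for $s$. Let $N_t=\lfloor s_t\rfloor+b_t$ for independent fair bits $b_t$. Independently for each $t$, let a uniformly random set of $N_t$ ordinary items occur at the $t$-th probe. Write $X\in\{0,1\}^{U\times m}$ for the resulting matrix. By Lemma 12, the stream is in $\mathcal S_T$ except with negligible probability.

Take an efficient $(\epsilon,\delta)$-DP mechanism with $\delta=T^{-1/2}$. Let $y_t$ be its answer at the $t$-th probe, divided by $U$ and clipped to $[0,1]$. We will show that $\mathbb E|y_t-N_t/U|\ge1/24-o(1)$ for some $t$. This suffices, since $(U/100,0.01)$-utility would bound that expectation by $0.02+o(1)$.

Let $\Psi_t(r,p)$ be the expectation of $y_t$ when $N_t$ is set to $r$ and $s_t$ to $p$, with the other coordinates drawn as above. We bound its dependence on each argument.

*Dependence on the vault.* Apply Lemma 14 with $X$ hardwired, and average over $s$ and $X$. For $p$ uniform in $[U/3,2U/3]$, this gives
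$$\sum_t\mathbb E_p\Big[|\partial_p\Psi_t(\lfloor p\rfloor,p)|+|\partial_p\Psi_t(\lfloor p\rfloor+1,p)|\Big]\le2\Xi,\tag{4}$$
where $\partial_p$ acts on the second argument only.

*Dependence on the ordinary items.* Condition on $s$ and the vault. Write $a_t=\lfloor s_t\rfloor$ and
$$\Gamma_t=\mathbb E[y_t\mid b_t=1]-\mathbb E[y_t\mid b_t=0]=2\,\mathbb E[y_t(2b_t-1)].$$
For an ordinary item $i$, define
$$Z_{it}=\mathbf 1\Big[\sum_{i'\ne i}X_{i't}=a_t\Big]\Big(\frac{U X_{it}}{a_t+1}-\frac{U(1-X_{it})}{U-a_t}\Big).$$
Then $|Z_{it}|\le3$. Checking the two values of $b_t$ shows that $\frac1U\sum_iZ_{it}=2b_t-1$.

When the indicator is $1$, the conditional odds of $X_{it}=1$ against $X_{it}=0$ are $(a_t+1):(U-a_t)$. So, given the other rows of $X$, the variables $Z_{i1},\dots,Z_{im}$ are independent and have mean zero.

Let $W_i=\sum_t\mathrm{sign}(\Gamma_t)\,y_tZ_{it}$. If the mechanism is run with item $i$ deleted, Hoeffding's inequality gives $|W_i|\le3\Lambda\sqrt m$ except with negligible probability. By privacy, applied for each fixed $X$, this bound fails on the real input with probability at most $\delta+\mathrm{negl}$. Always $|W_i|\le3m$, so
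$$\sum_t|\Gamma_t|=\frac2U\sum_i\mathbb E\,W_i\le6\Lambda\sqrt m+6m(\delta+\mathrm{negl})\le\Xi .$$
Averaging over $s$ and the vault gives
$$\sum_t\mathbb E_p\big|\Psi_t(\lfloor p\rfloor+1,p)-\Psi_t(\lfloor p\rfloor,p)\big|\le\Xi .\tag{5}$$

*Combining the bounds.* With $\{p\}$ the fractional part of $p$, let
$$\Phi_t(p)=(1-\{p\})\Psi_t(\lfloor p\rfloor,p)+\{p\}\Psi_t(\lfloor p\rfloor+1,p).$$
This function is continuous and piecewise smooth. By (4) and (5), $\sum_t\mathbb E_p|\Phi_t'(p)|\le3\Xi$. So for some $t$, its total variation on $[U/3,2U/3]$ is at most $U\Xi/m=o(1)$.

The variable $p/U$ is uniform on an interval of length $1/3$, so its mean distance from any constant is at least $1/12$. Hence $\mathbb E_p|\Phi_t(p)-p/U|\ge1/12-o(1)$.

On the other hand, $p=(1-\{p\})\lfloor p\rfloor+\{p\}(\lfloor p\rfloor+1)$, and each value of $b_t$ has probability $1/2$. This gives
$$\mathbb E_p|\Phi_t(p)-p/U|\le2\,\mathbb E|y_t-N_t/U| .$$
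The theorem follows with $\alpha=U/100$. ∎

## 7 Event-Level DP: Proof of Theorem 5

Read the first $Q$ strings of each item $u\in[U]$ as a vault $D_u$. For $t\in[m]$, let $O_t(D_u)$ be coordinate $t$ of $\mathrm{Open}(D_u)/H$, clipped to $[0,1]$.

Define $g_{Q+t}$ as the average of $O_t(D_u)$ over a fixed list of $\mathrm{poly}(T)$ coin strings. By Hoeffding's inequality and a union bound over all vaults, some list makes this average within $1/T$ of $\mathbb E\,O_t(D_u)$ for every vault and every $t$. At all other times let $g=0$.

### 7.1 Algorithm

Run Open once on each vault, with independent coins, and output $\sum_uO_t(D_u)$ at time $Q+t$. Output $0$ at all other times. By Hoeffding's inequality, all errors are at most $\Lambda\sqrt U+1=O(T^{1/4})$, except with negligible probability.

Replacing Open by $\mathrm{Open}^*$ one item at a time gives an indistinguishable mechanism. An event affects one slot of one vault, so that mechanism is $(4/w,\mathrm{negl})$-DP.

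### 7.2 Lower Bound

Suppose an efficient $(\epsilon,T^{-1/2})$-DP mechanism has $(U/100,0.01)$-utility. For $s\in[0,H]^m$, give every item an independent random vault for $s$. Let $\Phi_t(s)$ be the expectation of the answer at time $Q+t$, after dividing it by $U$ and clipping to $[0,1]$.

By Lemmas 11 and 12, $|f_{Q+t}/U-s_t/H|\le0.01+o(1)$ except with negligible probability. Utility then gives $|\Phi_t(s)-s_t/H|\le0.04$ for every $s$. So $\Phi_t$ rises by at least $0.9$ as $s_t$ goes from $0$ to $H$. For uniform $s$, it follows that
$$\mathbb E_s\sum_t\Big|\frac{\partial\Phi_t}{\partial s_t}\Big|\ge\frac{0.9\,m}{H}.$$

By the chain rule, each derivative is a sum of $U$ contributions, one from each vault. Apply Lemma 14 to each vault with the others hardwired. This bounds the left side by $U\Xi\le m/(\Lambda H)$, a contradiction. ∎

## 8 Conclusions and Open Questions

Computational privacy can reduce the additive error of an efficient trusted curator by a polynomial factor, even for counts of distinct items. The low-dimensional barrier of [GKY11, BCV16] therefore does not extend to polynomially many answers.

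The class $\mathcal S_T$ and the functions $g_t$ are designed for the separation, and three questions remain open.

1. Can CDP beat *unbounded* DP mechanisms in additive error on polynomially many answers, as it does for the task of [GIKKM23]?
2. Is there a separation for counting queries with utility required on every dataset?
3. Can the CDP error in Theorem 5 be reduced to $T^{o(1)}$ while the lower bound is kept?
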